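\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trace}{trace}

\title{A construction and an upper bound for clique-free pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bishnoi, Ihringer and Pepe constructed optimally pseudorandom $K_k$-free graphs on $n$ vertices with edge density $\Theta(n^{-1/(k-1)})$, and the best possible density has been conjectured to be $\Theta(n^{-1/(2k-3)})$.
We construct such graphs with density $\Theta(n^{-1/k})$ for every $k\geq 3$.
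We also disprove the conjecture for all large $k$, by showing that the density is $O(n^{-1/(2k-ck^{1/3})})$ for an absolute constant $c>0$.
\end{abstract}

\section{Introduction}
The edges of a regular graph are distributed much as in a random graph when its non-trivial eigenvalues are small; see the survey of Krivelevich and Sudakov \cite{KS06}.
An \textit{$(n,d,\lambda)$-graph} has $n$ vertices, is regular of degree $d$, and has all eigenvalues apart from the largest one bounded by $\lambda$ in absolute value.
For $d<n/2$ one cannot do better than $\lambda=O(\sqrt d)$, and graphs achieving this are called \textit{optimally pseudorandom}.

We are interested in how large the \textit{edge density} $p=d/n$ of such a graph can be if it contains no $K_k$.
Repeated use of the expander mixing lemma shows that a $K_k$-free $(n,d,\lambda)$-graph has $\lambda=\Omega(dp^{k-2})$ (see \cite{KS06,SSV05}). For optimally pseudorandom graphs this says that
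\begin{equation}\label{eq:old}
 \frac dn=O\left(n^{-1/(2k-3)}\right).
\end{equation}
It has been conjectured that \eqref{eq:old} is tight for every $k$ (see \cite{KSS04,SSV05,CFZ14} and the recent survey \cite{Morris26}).
Alon \cite{Alon94} proved this for $k=3$, and other constructions were later given by Conlon \cite{Conlon17} and Kopparty \cite{Kopparty}.
The case $k=4$ was settled recently by Han, Ihringer and Van Maldeghem \cite{HIVM26}, who found graphs of density $\Theta(n^{-1/5})$ in the split Cayley hexagon.
For general $k$, Alon and Krivelevich \cite{AK97} reached density $\Theta(n^{-1/(k-2)})$, and Bishnoi, Ihringer and Pepe \cite{BIP20} improved this to $\Theta(n^{-1/(k-1)})$.
The latter density was obtained again in \cite{LMM,MP22}, but it has remained the record for $k\geq6$, and $n^{-1/k}$ was singled out in \cite{BIP20,MP22} as the next barrier.

We improve both bounds.
In Section~\ref{sec:con} we construct optimally pseudorandom $K_k$-free graphs with $d/n=\Theta(n^{-1/k})$ for all $k\geq 3$ (Theorem~\ref{thm:con}). These are denser than all earlier examples when $k\geq 6$.
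In Section~\ref{sec:upper} we prove that every optimally pseudorandom $K_k$-free graph with $k\geq150^3$ satisfies
\[
 \frac dn=O\left(n^{-1/(2k-2\delta+1)}\right),\qquad\text{where }\delta=\left\lfloor k^{1/3}/150\right\rfloor
\]
(Theorem~\ref{thm:upper}). In particular, the conjecture is false for every $k\geq 10^8$.

\section{Construction}\label{sec:con}

Let $q\geq4$ be a power of $2$, let $e\geq 2$, and put $Q=q^e$.
We write $\Tr:\FF_Q\to\FF_q$ and $\tr:\FF_q\to\FF_2$ for the trace maps.
Fix $\theta\in\FF_Q$ with $\FF_Q=\FF_q(\theta)$ and $\tr\Tr\theta=1$.
This is possible since $Q/2$ elements meet the second condition and fewer than $2q^{e/2}\leq Q/2$ fail the first. Let
\[
 S=\{z\in\FF_Q:\ \Tr z=1,\ \tr\Tr(\theta z)=0\}.
\]
As $\theta\notin\FF_q$, we have $|S|=Q/(2q)$.
For $x=(x_1,x_2)$ and $y=(y_1,y_2)$ in $\FF_Q^2$, put $[x,y]=x_1y_2+x_2y_1$. This form is symmetric and alternating.
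Let $\Gamma(2e,q)$ be the graph on $\FF_Q^2\setminus\{0\}$ in which $x$ and $y$ are adjacent if $[x,y]\in S$.
Let $\Gamma(2e-1,q)$ be its subgraph induced on the neighborhood of $(1,0)$.
This defines $\Gamma(k,q)$ for all $k\geq 3$.

\begin{remark}
In \cite{BIP20,MP22} the largest cliques of an orthogonality graph are destroyed by discarding vertices, which lowers the clique number by one.
We discard edges instead. The graph defined by $\Tr[x,y]=1$ alone contains $K_{2e+1}$, and the second condition in $S$ lowers its clique number by at least two.
Conditions on the absolute trace were used earlier to avoid cliques by Kopparty \cite{Kopparty} and by Mattheus and Pavese \cite{MP22}.
\end{remark}

\begin{lemma}\label{lem:free}
The graph $\Gamma(k,q)$ is $K_k$-free.
\end{lemma}
\begin{proof}
It is enough to treat $k=2e$. View $\FF_Q^2$ as a $k$-dimensional space over $\FF_q$ with the form $\beta(x,y)=\Tr[x,y]$.
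Suppose that $v_1,\dots,v_k$ is a clique, and put $v_i^*=\sum_{j\neq i}v_j$.
Since $k$ is even, $\beta(v_i,v_i^*)=k-1=1$ and $\beta(v_l,v_i^*)=k-2=0$ for $l\neq i$.
So the $v_i$ form a basis with dual basis $v_i^*$.
The $\FF_q$-linear map $\phi(x_1,x_2)=(\theta x_1,0)$ has trace $\Tr\theta$, and it satisfies $\beta(\phi x,y)+\beta(\phi y,x)=\Tr(\theta[x,y])$.
Computing its trace in our basis gives
\[
 \Tr\theta=\sum_i\beta(\phi v_i,v_i^*)=\sum_{i<j}\Tr(\theta[v_i,v_j]).
\]
Applying $\tr$ to both sides yields $1=0$.
\end{proof}

For the eigenvalues, let $\psi(z)=(-1)^{\tr\Tr z}$ and $P=\FF_q\cup(\theta+\FF_q)$. By orthogonality of characters,
\begin{equation}\label{eq:fourier}
 1_S(z)=\frac1{2q}\sum_{t\in\FF_q}(-1)^{\tr t}\bigl(\psi(tz)+\psi((t+\theta)z)\bigr).
\end{equation}
Hence $\widehat S(c)=\sum_{z\in S}\psi(cz)$ is $\pm|S|$ for $c\in P$ and is zero otherwise.
We also need the following form of Weil's bound (see \cite{PS90} or \cite[Sec.~4]{FW14}): for every multiplicative character $\chi$ of $\FF_Q=\FF_q(\theta)$,
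\begin{equation}\label{eq:weil}
 \Bigl|\sum_{t\in\FF_q}(-1)^{\tr t}\chi(t+\theta)\Bigr|\leq e\sqrt q.
\end{equation}

\begin{theorem}\label{thm:con}
For every $k\geq3$, the graph $\Gamma(k,q)$ is a $K_k$-free $(n,d,\lambda)$-graph with $n=\Theta(q^k)$, $d=\Theta(q^{k-1})$ and $\lambda=k\sqrt d$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:free} it remains to find the parameters. Let $A$ be the adjacency matrix, and note that $e+1\leq k$.

First let $k=2e$. Then $n=q^k-1$ and $d=Q|S|=q^{k-1}/2$.
Two vertices which are independent over $\FF_Q$ have $|S|^2$ common neighbors, while $x$ and $cx$ have $Q|S\cap c^{-1}S|$.
The functions with sum zero are spanned by those among them that satisfy $f(cx)=\chi(c)f(x)$ for some character $\chi$ of $\FF_Q^*$. For such a function,
\[
 A^2f=\sum_{c\in\FF_Q^*}\bigl(Q|S\cap c^{-1}S|-|S|^2\bigr)\chi(c)\,f.
\]
If $\chi$ is trivial, the factor in front of $f$ is $|S|^2\leq d$. Otherwise it is $Q|\sum_{z\in S}\chi(z)|^2$.
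Substituting \eqref{eq:fourier} and taking out a Gauss sum of modulus $\sqrt Q$, we obtain
\[
 \Bigl|\sum_{z\in S}\chi(z)\Bigr|=\frac{\sqrt Q}{2q}\,\Bigl|\sum_{t\in\FF_q^*}(-1)^{\tr t}\bar\chi(t)+\sum_{t\in\FF_q}(-1)^{\tr t}\bar\chi(t+\theta)\Bigr|.
\]
The first sum on the right is a Gauss sum over $\FF_q$, so it has modulus at most $\sqrt q$. By \eqref{eq:weil}, the factor is therefore at most $(e+1)^2d/2$.

Now let $k=2e-1$. The vertices are the vectors $(zw,z)$ with $z\in S$ and $w\in\FF_Q$, and adjacency means that $zz'(w+w')\in S$.
Thus $n=Q|S|=q^k/2$ and $d=|S|^2=q^{k-1}/4$.
For each $c\in\FF_Q$, the matrix $A$ preserves the space of functions $g(z)\psi(cw)$, and it acts on $g$ by the $S\times S$ matrix with entries $\widehat S(c/(zz'))$.
For $c=0$ this matrix has the simple eigenvalue $d$, and its other eigenvalues vanish.
For $c\neq0$, fix $z$ and put $\zeta=c/z$. A non-zero entry in row $z$ has $z'=\zeta/u$ for some $u\in P\setminus\{0\}$ with $\Tr(\zeta/u)=1$.
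This equation has at most one solution $u\in\FF_q^*$. For $u=t+\theta$ it reads
\[
 \sum_{i=0}^{e-1}\frac{\zeta^{q^i}}{t+\theta^{q^i}}=1,
\]
which becomes a monic equation of degree $e$ in $t$ once denominators are cleared.
So each row has at most $e+1$ non-zero entries, and all eigenvalues are at most $(e+1)|S|=(e+1)\sqrt d$ in absolute value.
\end{proof}

\section{Upper bound}\label{sec:upper}

The argument is modelled on the collinearity graph of a polar space.
There a clique spans a totally singular subspace $L$, and the neighborhood of a further clique $W$ cuts out a smaller subspace of $L$, which still contains arbitrarily large cliques when the field is large.
We show that a $K_k$-free graph which comes close to \eqref{eq:old} must contain a substitute for $L$, and then we find a $K_k$ in the same way.

Fix integers $\delta\geq1$ and $k\geq(150\delta)^3$, and put
\[
 a=k-\delta,\qquad m=80000\delta^2,\qquad b=a-m+1,\qquad r=b-2.
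\]
Note that $r>33\delta m$. Implied constants depend only on $k$, the number $p>0$ is sufficiently small in terms of $k$, and $o(\cdot)$ refers to $p\to0$.

Let $H$ be a graph with vertex set $V$ and adjacency matrix $A$.
We write $\mu$ for the uniform probability measure on $V$ and on its Cartesian powers. Expectations over vertices are uniform, and $\langle f,g\rangle=\EE fg$.
A kernel $M$ on $V\times V$ acts by $Mf(x)=\EE_yM(x,y)f(y)$. It has trace $\EE_xM(x,x)$, Hilbert--Schmidt norm $\|M\|_2=(\EE_{x,y}M(x,y)^2)^{1/2}$ and operator norm $\|M\|$.
Let $U(x,y)=A(x,y)/p-1$. We call $H$ an \textit{$\ell$-expander} if $\|U\|\leq 2p^\ell$; it need not be regular.
An $(n,d,\lambda)$-graph with $p=d/n$ has $\|U\|\leq\lambda/d$, and passing to the subgraph induced on a set $Y$ multiplies $\|U\|$ by at most $1/\mu(Y)$.

Cliques are ordered tuples, and $N(X)$ is the common neighborhood of the entries of $X$, with $N(\emptyset)=V$.
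A clique is \textit{$\kappa$-typical} if each subset $X$ of its entries has $\kappa^{-1}p^{|X|}\leq\mu(N(X))\leq\kappa p^{|X|}$.
For a $j$-tuple $K$, let $w(K)=p^{-\binom j2}$ if $K$ is a clique and $w(K)=0$ otherwise. Put
\[
 c_j(Y)=\EE_{K\in V^j}\,w(K)1_{Y^j}(K).
\]
The first lemma is a quantitative version of the standard mixing and counting lemmas (cf.~\cite{KS06}).

\begin{lemma}\label{lem:basic}
Let $H$ be an $\ell$-expander and let $Y\subseteq V$.
\begin{enumerate}
\item[(a)] We have $\EE_x\bigl(\mu(N(x)\cap Y)/p-\mu(Y)\bigr)^2\leq4p^{2\ell}\mu(Y)$. In particular, if $Y\neq\emptyset$, the vertices $x$ with $|\mu(N(x)\cap Y)-p\mu(Y)|>\eta p\mu(Y)$ have measure at most $4p^{2\ell}/(\eta^2\mu(Y))$.
\item[(b)] For $1\leq j\leq k$ we have $c_j(Y)=\mu(Y)^j+O\bigl(p^{\ell-j}(\mu(Y)+p^{\ell-j})^{j-1}\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The left side in (a) is $\|U1_Y\|^2$. For (b), given a graph $F$ on $\{1,\dots,j\}$, let
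\[
 c_F=\EE\prod_i1_Y(y_i)\prod_{il\in E(F)}A(y_i,y_l)/p.
\]
We prove the estimate for every $c_F$ by induction on $j$. If $F$ has no edges, then $c_F=\mu(Y)^j$.
Otherwise let $12$ be an edge. Deleting it changes $c_F$ by a weighted average over $y_3,\dots,y_j$ of $\langle f_1,Uf_2\rangle$, where $f_i$ is the product of the other factors involving $y_i$.
Since $0\leq f_i\leq p^{2-j}$, we have
\[
 |\langle f_1,Uf_2\rangle|\leq p^\ell(\|f_1\|^2+\|f_2\|^2)\leq p^{\ell+2-j}(\EE f_1+\EE f_2).
\]
So the change is at most $p^{\ell+2-j}(c_{F-2}+c_{F-1})$, where $F-i$ is $F$ without the vertex $i$. By induction this lies within the error term. Now delete the edges one at a time.
\end{proof}

Put $\eta=p^{11\delta}$. Call a vertex $x$ \textit{normal} if $|\mu(N(x))-p|\leq\eta p$.
Two normal vertices $x$ and $x'$, possibly equal, are \textit{twins} if $|\mu(N(x,x'))-p^2|>3\eta p^2$.
By Lemma~\ref{lem:basic}(a), in a $b$-expander
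\begin{equation}\label{eq:fewtwins}
 \text{the twins of any vertex have measure }O(p^{2b-1-22\delta}).
\end{equation}
The main step is to show that this is nearly attained when there are no large cliques.

\begin{lemma}\label{lem:twins}
Let $H$ be a $K_{b+\delta}$-free $b$-expander. Let $\cF$ be a set of $4$-typical $(r+1)$-cliques $(x,K)$ with $\mu(\cF)=\Omega(p^{\binom{r+1}2})$.
Then the triples $(x,x',K)$ such that $x$ and $x'$ are twins and $(x,K),(x',K)\in\cF$ have measure $\Omega(p^{2r+11\delta}\mu(\cF))$.
\end{lemma}
\begin{proof}
\emph{Step 1: sparse sets.}
Let $\Phi_K$ be the set of normal $x$ with $(x,K)\in\cF$.
By Lemma~\ref{lem:basic}, the vertices that are not normal have measure $O(p^{2b-22\delta})=o(1)$, and $c_r(N(x))=O(p^r)$ for every $x$ occurring in $\cF$.
Hence $\EE_Kw(K)\mu(\Phi_K)=\Omega(p^r)$.
Also $\mu(\Phi_K)\leq4p^r$ and $\EE_Kw(K)=O(1)$.
So there is a set $\mathcal K$ of $r$-cliques with $\EE_Kw(K)1_{\mathcal K}(K)=\Omega(1)$ such that $\mu(\Phi_K)=\Omega(p^r)$ for all $K\in\mathcal K$.

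For $K\in\mathcal K$, start with $I=\Phi_K$. As long as $I$ induces average degree above $p|I|/2$, replace it by the neighborhood in $I$ of a vertex of largest degree.
Since $\Phi_K$ is $K_{\delta+2}$-free, this happens at most $\delta$ times. For the final set $I$ put $f_K=1_I/\mu(I)$, so that
\[
 0\leq f_K=O(p^{-r-\delta}),\qquad\|f_K\|^2=O(p^{-r-\delta}),\qquad\langle f_K,Uf_K\rangle\leq-1/2.
\]
Let $f_K=0$ for $K\notin\mathcal K$, and define $M(x,x')=\EE_Kw(K)f_K(x)f_K(x')$. This kernel is positive semidefinite, and
\begin{equation}\label{eq:M}
 \trace M=O(p^{2-b-\delta}),\qquad-\trace(MU)=\Omega(1).
\end{equation}

\emph{Step 2: the size of $M$.}
For $u\in\{0,\delta\}$ and a $u$-clique $T$, let
\[
 M_T(x,x')=p^{\binom u2}\,\EE_{K'\in V^{r-u}}\,w(T,K')f_{(T,K')}(x)f_{(T,K')}(x').
\]
Then $M=\EE_Tw(T)M_T$, and $M_T$ is positive semidefinite and supported on $N(T)\times N(T)$. Moreover,
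\[
 M_T(x,x')=O\bigl(p^{-2r-2\delta-u(r-u)}\,c_{r-u}(N(T,x,x'))\bigr).
\]
If $M_T(x,x')\neq0$, then $\mu(N(T))=\Theta(p^u)$ and $\mu(N(T,x))=\Theta(p^{u+1})$ by typicality.
As $b-(r-u)=u+2$, Lemma~\ref{lem:basic}(b) gives $M_T(x,x')=O(p^{-r-u-2\delta})$.
For each such $x$, all $x'$ outside a set of measure $O(p^{2b-u-1})$ have $\mu(N(T,x,x'))=O(p^{u+2})$, and for them $M_T(x,x')=O(p^{-2u-2\delta})$. Therefore
\[
 \|M_T\|_2^2=O\bigl(p^{2u}p^{-4u-4\delta}+p^up^{2b-u-1}p^{-2r-2u-4\delta}\bigr)=O(p^{-2u-4\delta}).
\]
Taking $u=0$ and $u=\delta$, we get
\begin{equation}\label{eq:size}
 \max M=O(p^{-r-2\delta}),\qquad\|M\|_2=O(p^{-2\delta}),\qquad\|M_T\|_2=O(p^{-3\delta}),
\end{equation}
where from now on $T$ is a $\delta$-clique.

\emph{Step 3: the large eigenvalues of $M$.}
Let $\sigma=p^{b+\delta}$, and let $\Pi$ be the orthogonal projection onto the eigenspaces of $M$ with eigenvalue at least $\sigma$.
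We have $\|M-\Pi M\|_2^2\leq\sigma\trace M=O(p^2)$ and $\|U\|_2^2=O(1/p)$, so $\trace((M-\Pi M)U)=o(1)$.
Since $|\trace(\Pi MU)|\leq\|U\|\trace(\Pi M)$, it follows from \eqref{eq:M} that
\begin{equation}\label{eq:top}
 \trace(\Pi M)=\Omega(p^{-b}).
\end{equation}

\emph{Step 4: restricting them to $N(T)$.}
Let $D$ be multiplication by $1_{N(T)}$. Put $g_T=p^{-\delta}1_{N(T)}-1$, and regard this too as a multiplication operator.
The operators $D\Pi D$ and $\Pi D\Pi$ have the same non-zero eigenvalues.
So the positive part of $D\Pi D-p^\delta\,\mathrm{Id}$ has Hilbert--Schmidt norm at most $\|\Pi D\Pi-p^\delta\Pi\|_2=p^\delta\|\Pi g_T\Pi\|_2$.
As $M_T=DM_TD$ is positive semidefinite,
\[
 \trace(\Pi M_T)=\trace(D\Pi DM_T)\leq p^\delta\trace M_T+p^\delta\|\Pi g_T\Pi\|_2\|M_T\|_2.
\]
Average this over $T$ with weight $w(T)$. By \eqref{eq:M}, the first term on the right contributes only $O(p^{2-b})$.
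Thus \eqref{eq:size}, \eqref{eq:top} and the Cauchy--Schwarz inequality give $\EE_Tw(T)\|\Pi g_T\Pi\|_2^2=\Omega(p^{4\delta-2b})$.
Since $M-\sigma\Pi$ is positive semidefinite,
\[
 \sigma^2\|\Pi g_T\Pi\|_2^2\leq\trace(g_TMg_TM)=\EE_{x,x'}\,g_T(x)g_T(x')M(x,x')^2.
\]
Writing $R(x,x')=\EE_Tw(T)g_T(x)g_T(x')$, we conclude that
\begin{equation}\label{eq:RMM}
 \EE_{x,x'}R(x,x')M(x,x')^2=\Omega(p^{6\delta}).
\end{equation}

\emph{Step 5: only twins contribute.}
Expanding the definition of $R$ gives
\[
 R(x,x')=p^{-2\delta}c_\delta(N(x,x'))-p^{-\delta}c_\delta(N(x))-p^{-\delta}c_\delta(N(x'))+c_\delta(V).
\]
The kernel $M$ is supported on pairs of normal vertices. For such a pair, Lemma~\ref{lem:basic}(b) and $b\geq12\delta+2$ show that $R=O(p^{-\delta})$, and that $R=O(\eta)$ unless they are twins.
So pairs that are not twins contribute $O(\eta\|M\|_2^2)=O(p^{7\delta})$ to \eqref{eq:RMM}.
For twins, we bound one factor $M$ by \eqref{eq:size} and the other by
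\[
 M(x,x')=O(p^{-2r-2\delta})\,\EE_Kw(K)1_{\Phi_K}(x)1_{\Phi_K}(x').
\]
This leaves
\[
 \EE_Kw(K)\,\mu\bigl(\{(x,x')\in\Phi_K^2:x,x'\text{ are twins}\}\bigr)=\Omega(p^{3r+11\delta}).
\]
The lemma follows, because $\mu(\cF)=O(p^{\binom r2+r})$ by Lemma~\ref{lem:basic}(b).
\end{proof}

From here on, suppose for a contradiction that $G$ is a $K_k$-free $(n,d,\lambda)$-graph with $d/n=p$ and $\lambda\leq dp^a$. Measures now refer to $G$, which is an $a$-expander. Put
\[
 \alpha=p^{2a-m+11\delta}.
\]
If $B'$ is a $2$-typical $(m-1)$-clique, then $G[N(B')]$ is a $K_{b+\delta}$-free $b$-expander. By \eqref{eq:fewtwins}, the twins of a vertex in that graph have measure $O(\alpha p^{-33\delta})$ in $G$.

Let $\cC$ be the set of $2$-typical $(m+r)$-cliques. We write them as $(B,K)$, where $B=(x_1,\dots,x_m)$.
Build a clique one vertex at a time, requiring each new vertex $y$ to satisfy $\mu(N(X,y))=(1\pm p)p\,\mu(N(X))$ for all subsets $X$ of the earlier ones.
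After $i\leq m+r-1=a-2$ steps, this rules out a set of measure $O(p^{2a-i-2})=o(p^i)$.
Comparing with Lemma~\ref{lem:basic}(b), we see that $\mu(\cC)=(1+o(1))p^{\binom{m+r}2}$ and that $\cC$ contains a $1-o(1)$ fraction of all $(m+r)$-cliques.

For $1\leq i\leq m$, an \textit{$i$-exchange} of $(B,K)\in\cC$ replaces $x_i$ by a twin of $x_i$ in the graph $G[N(B\setminus x_i)]$. This is a symmetric relation on $\cC$.

\begin{lemma}\label{lem:core}
There is a set $\cC^*\subseteq\cC$ with $|\cC^*|\geq\frac34|\cC|$ such that, for every $i$, every member of $\cC^*$ has at least $\alpha n$ $i$-exchanges in $\cC^*$.
\end{lemma}
\begin{proof}
Repeatedly delete a clique which, for some $i$, has fewer than $\alpha n$ $i$-exchanges among the remaining ones, and record it in a set $\cD_i$.
On average, a member of $\cD_i$ then has at most $2\alpha n$ $i$-exchanges in $\cD_i$.
It suffices to show that $|\cD_i|\leq|\cC|/(4m)$, so suppose not.

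Group the members of $\cD_i$ according to $B'=B\setminus x_i$. Each group is a set $\cF$ of $4$-typical $(r+1)$-cliques in $G[N(B')]$.
The $(m-1)$-cliques have measure $O(p^{\binom{m-1}2})$, and
\[
 \binom{m+r}2=\binom{m-1}2+(m-1)(r+1)+\binom{r+1}2.
\]
Hence at least half of $\cD_i$ lies in groups that have measure $\Omega(p^{\binom{r+1}2})$ within their own graph $G[N(B')]$.
Lemma~\ref{lem:twins} applies to these groups. It shows that the average number of $i$-exchanges within $\cD_i$ is $\Omega(p^{2r+11\delta}p^{m-1}n)=\Omega(p^{-3}\alpha n)$, a contradiction.
\end{proof}

We can now find the substitute for the span of a clique.

\begin{lemma}\label{lem:span}
There are a $2$-typical $m$-clique $B$ and a set of vertices $L$ with $\alpha/2\leq\mu(L)=O(p^{2a-m})$ such that the following holds for at least half of the $r$-cliques $K$ in $N(B)$: we have $(B,K)\in\cC$, and the $m$-cliques in $L\cap N(K)$ have measure at least $\alpha^m/2$.
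\end{lemma}
\begin{proof}
Choose $B=(x_1,\dots,x_m)$ such that $(B,K)\in\cC^*$ for at least two thirds of the $r$-cliques $K$ in $N(B)$, there being at least one such $K$. Let
\[
 L=\{z:\mu(N(B,z))>2p\,\mu(N(B))\}.
\]
Then $\mu(L)=O(p^{2a-m})$ by Lemma~\ref{lem:basic}(a).
Call $(x_1',\dots,x_m')$ \textit{reachable} if, for each $i$, the tuple $B_i=(x_1',\dots,x_{i-1}',x_{i+1},\dots,x_m)$ is a $2$-typical clique and $x_i'$ is a twin of $x_i$ in $G[N(B_i)]$.
This notion does not involve $K$, and the reachable tuples have measure $O(\alpha^mp^{-33\delta m})$.
If $(B,K)\in\cC^*$, then performing a $1$-exchange, a $2$-exchange, and so on inside $\cC^*$ shows that the reachable $m$-cliques in $N(K)$ have measure at least $\alpha^m$.

Let $K$ be a uniformly random $r$-clique in $N(B)$. As $a-r=m+1$, Lemma~\ref{lem:basic}(b) gives $c_r(N(B))=\Theta(p^{mr})$, and it gives $c_r(N(B,z))=O(p^{(m+1)r})$ for $z\notin L$.
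So a fixed tuple with an entry outside $L$ lies in $N(K)$ with probability $O(p^r)$.
The reachable tuples in $N(K)$ that have an entry outside $L$ therefore have expected measure $O(\alpha^mp^{r-33\delta m})=o(\alpha^m)$.
The claim about $K$ follows from Markov's inequality, and it implies that $\mu(L)\geq\alpha/2$.
\end{proof}

Fix $B$ and $L$ as in Lemma~\ref{lem:span}, and put
\[
 s=211\delta,\qquad t=213\delta,\qquad j=m-s.
\]
The next lemma says that the neighborhood of a random $j$-clique in $N(K)$ is an almost $4$-wise independent sample of $L$.

\begin{lemma}\label{lem:sample}
There is an $r$-clique $K$ such that the $m$-cliques in $L\cap N(K)$ have measure at least $\alpha^m/2$ and, for $0\leq i\leq4$,
\begin{equation}\label{eq:sample}
 \EE_{X\in L^i}\bigl|p^{-(r+i)j}c_j(N(K,X))-1\bigr|=O(p^{s-12\delta}).
\end{equation}
\end{lemma}
\begin{proof}
Fix $i$. Choose the entries of $X$ independently from $L$. Then choose $K=(y_1,\dots,y_r)$ by picking each $y_l$ uniformly from $N(B,y_1,\dots,y_{l-1})$, stopping early if this set has measure below $p^{m+l-1}/2$.
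After $l$ vertices have been chosen in total, let $\tau_lp^l$ be the measure of their common neighborhood. So $\tau_0=1$, and we keep $\tau_l$ constant after an early stop.

Condition on the first $l$ choices. If the next vertex is drawn from the set $Z$, then Lemma~\ref{lem:basic}(a) gives
\[
 \EE(\tau_{l+1}-\tau_l)^2\leq\frac{4p^{2a-l}}{\mu(Z)}\,\tau_l.
\]
For an entry of $X$ we have $l\leq3$ and $\mu(Z)\geq\alpha/2$. For an entry of $K$ we have $l\leq r+3$ and $\mu(Z)\geq p^{m+r-1}/2$.
In both cases the right side is $O(v\tau_l)$, where $v=p^{m-11\delta-3}$.
Also $|\tau_{l+1}-\tau_l|\leq\tau_l/p$. Hence
\begin{align*}
 \EE|\tau_{l+1}^j-\tau_l^j|&=O\bigl(\tau_l^{j-1}\EE|\tau_{l+1}-\tau_l|+\EE|\tau_{l+1}-\tau_l|^j\bigr)\\
 &=O\bigl(v^{1/2}\tau_l^{j-1/2}+p^{2-j}v\tau_l^{j-1}\bigr)=O\bigl(p^{s-12\delta}(1+\tau_l^j)\bigr).
\end{align*}
By induction on $l$, the final value $\tau$ satisfies $\EE|\tau^j-1|=O(p^{s-12\delta})$.
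If there was no early stop, then Lemma~\ref{lem:basic}(b) and $a-j=r+s+1$ give
\[
 p^{-(r+i)j}c_j(N(K,X))=\tau^j+O\bigl(p^{s-3}(1+\tau^j)\bigr).
\]

By typicality, the process produces each $K$ with $(B,K)\in\cC$ with probability $\Theta(n^{-r}p^{-mr-\binom r2})$. Up to a constant, this is the reciprocal of the number of $r$-cliques in $N(B)$.
So the left side of \eqref{eq:sample} has average $O(p^{s-12\delta})$ over the cliques $K$ given by Lemma~\ref{lem:span}.
Summing over the five values of $i$, we find one $K$ that works for all of them.
\end{proof}

Fix this $K$. We pass to a subset in which $t$-cliques are much more common, using a fingerprint argument in the style of Kleitman and Winston \cite{KW82}.

\begin{lemma}\label{lem:dense}
There is a set $Y\subseteq L\cap N(K)$ with $\mu(Y)\geq p^{23\delta}\mu(L)$ such that a random element of $Y^t$ is a clique with probability at least $p^{t/8}$.
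\end{lemma}
\begin{proof}
Suppose not, and let $Y\subseteq L\cap N(K)$ have $\mu(Y)\geq p^{23\delta}\mu(L)$.
For $0\leq i\leq t$, call $F\in Y^i$ \textit{light} if appending $t-i$ random vertices of $Y$ gives a clique with probability less than $p^{(t-i)/8}$.
The empty tuple is light, and no $t$-clique is light.
If $F$ is light and $i<t$, then the set $Y_F$ of all $y\in Y$ for which $(F,y)$ is not light has $\mu(Y_F)<p^{1/8}\mu(Y)$.

Given an $m$-clique in $L\cap N(K)$, start with $Y=L\cap N(K)$.
Remove from the clique a maximal light tuple $F$ of distinct vertices. It has fewer than $t$ entries, and the rest of the clique lies in $Y_F$.
Replace $Y$ by $Y_F$ and repeat until $\mu(Y)<p^{23\delta}\mu(L)$.
This takes at most $184\delta$ rounds and removes at most $184\delta t\leq m/2$ vertices.
The removed tuples determine the final set $Y$, and there are $O(1)$ choices for their positions in the clique.
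So the $m$-cliques in $L\cap N(K)$ have measure $O(p^{23\delta m/2}\mu(L)^m)=o(\alpha^m)$, contrary to the choice of $K$.
\end{proof}

It remains to show that a $t$-clique of $Y$ survives the sampling. The use of the Cauchy--Schwarz inequality below is in the spirit of the sparse counting lemma of Conlon, Fox and Zhao \cite{CFZ14}.

\begin{lemma}\label{lem:final}
There is a $j$-clique $W$ in $N(K)$ such that $Y\cap N(W)$ contains a $t$-clique.
\end{lemma}
\begin{proof}
In this proof, all expectations over vertices are taken in $Y$.
Let $W$ be a uniformly random $j$-clique in $N(K)$, and let $\xi=p^{-j}1_{N(W)}$. For an $i$-tuple $X$ we have $\EE_W\prod_{z\in X}\xi(z)=p^{-ij}c_j(N(K,X))/c_j(N(K))$.
Passing from $L^i$ to $Y^i$ in \eqref{eq:sample} costs a factor of at most $p^{-92\delta}$. Hence, with $\epsilon=p^{s-104\delta}=p^{107\delta}$,
\begin{equation}\label{eq:four}
 \EE_{X\in Y^i}\Bigl|\EE_W\prod_{z\in X}\xi(z)-1\Bigr|=O(\epsilon)\qquad\text{for }0\leq i\leq4.
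\end{equation}
Let $h(x,x')=\EE_yA(x,y)A(x',y)$ and $h_W(x,x')=\EE_y\xi(y)A(x,y)A(x',y)$, and consider
\begin{align*}
 Z_1&=(\EE_x\xi(x)-1)^2,\\
 Z_2&=\EE_{x,x'}(\xi(x)-1)(\xi(x')-1)\,h(x,x')^{t-1},\\
 Z_3&=\EE_{x,x'}(\xi(x)+1)(\xi(x')+1)\,(h_W(x,x')-h(x,x'))^2.
\end{align*}
These are non-negative, since $Z_2=\EE_{y_1,\dots,y_{t-1}}\bigl(\EE_x(\xi(x)-1)\prod_lA(x,y_l)\bigr)^2$.
Each of them is an average, over at most four independent vertices, of a weight in $[0,1]$ not depending on $W$ times a product of factors $\xi\pm1$, at least one of which is $\xi-1$.
Expanding the product and using \eqref{eq:four}, we see that each has mean $O(\epsilon)$.
Fix $W$ such that all three are $O(\epsilon)$. In particular, $h_W\leq\EE_x\xi(x)\leq2$.

For $0\leq i\leq t$, let
\[
 \Lambda_i=\EE_{x_1,\dots,x_t}\prod_{l\leq i}\xi(x_l)\prod_{l<l'}A(x_l,x_{l'}).
\]
To estimate $\Lambda_i-\Lambda_{i-1}$, average over $x_i$ first, bound the factors $A$ not involving $x_i$ by $1$, and apply the Cauchy--Schwarz inequality in the other variables with weight $\prod_{l<i}\xi(x_l)$. This gives
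\[
 (\Lambda_i-\Lambda_{i-1})^2\leq2^{i-1}\,\EE_{x,x'}(\xi(x)-1)(\xi(x')-1)\,h_W(x,x')^{i-1}h(x,x')^{t-i}.
\]
Replacing $h_W$ by $h$ turns the expectation into $Z_2$, with an error of
\[
 O\bigl(\EE_{x,x'}(\xi(x)+1)(\xi(x')+1)|h_W(x,x')-h(x,x')|\bigr)=O(Z_3^{1/2}).
\]
So $\Lambda_t=\Lambda_0+O(\epsilon^{1/4})$. Here $\Lambda_0\geq p^{213\delta/8}$ by Lemma~\ref{lem:dense}, while $\epsilon^{1/4}=p^{214\delta/8}$. Therefore $\Lambda_t>0$, as required.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $\delta\geq1$ and $k\geq(150\delta)^3$ be integers. There is a constant $p_0=p_0(k)>0$ such that every $K_k$-free $(n,d,\lambda)$-graph with $0<d/n\leq p_0$ satisfies
\[
 \lambda>d\,(d/n)^{k-\delta}.
\]
Consequently, every optimally pseudorandom $K_k$-free graph has edge density $O(n^{-1/(2k-2\delta+1)})$.
\end{theorem}
\begin{proof}
If the inequality fails, then the lemmas above apply. As $Y\subseteq N(K)$, the cliques $K$ and $W$ and the $t$-clique of Lemma~\ref{lem:final} together form a clique of order
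\[
 r+j+t=a-1-s+t=k+\delta-1\geq k,
\]
a contradiction.
Now let $\lambda\leq C\sqrt d$. If $p=d/n\leq p_0$, then the inequality gives $np^{2k-2\delta+1}<C^2$. If $p>p_0$, then $n$ is bounded by \eqref{eq:old}, and there is nothing to prove.
\end{proof}

\section{Conclusion}
Let $\gamma(k)$ be the supremum of the numbers $\gamma$ for which there is an infinite family of optimally pseudorandom $K_k$-free graphs with density $\Omega(n^{-1/\gamma})$.
By \cite{Alon94,HIVM26} we have $\gamma(3)=3$ and $\gamma(4)=5$, and our results show that
\[
 k\leq\gamma(k)\leq2k-\Omega(k^{1/3})
\]
for large $k$. We have not determined $\gamma(k)$, and it would be interesting to decide whether $\gamma(k)/k$ tends to $1$, to $2$, or to something in between.
We made no attempt to optimize the constants in Theorem~\ref{thm:upper}, and it leaves open whether \eqref{eq:old} is tight for small $k\geq5$.
For $k=5$ our graphs only match the density of those in \cite{HIVM26}, so $5\leq\gamma(5)\leq7$.

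Mubayi and Verstra\"ete \cite{MV24} showed that graphs attaining \eqref{eq:old} would give $R(k,t)=t^{k-1+o(1)}$ for the off-diagonal Ramsey numbers.
Brada\v{c} \cite{Bradac26} has since proved this estimate with a construction that is not optimally pseudorandom.
By Theorem~\ref{thm:upper}, the graphs needed for the original approach do not exist when $k$ is large.

\end{document}
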